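\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\f}{\mathbf{f}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\D}{\Delta}
\newcommand{\oD}{\overline{\Delta}}
\newcommand{\la}{\lambda}
\newcommand{\dual}{^{\circledast}}
\DeclareMathOperator{\Hom}{Hom}
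\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Coind}{CoInd}
\DeclareMathOperator{\Seq}{Seq}
\DeclareMathOperator{\Des}{Des}
\DeclareMathOperator{\pr}{pr}

\title[KLR algebras of arbitrary type]{Standard modules and PBW bases for KLR algebras of arbitrary symmetrisable type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that KLR algebras of any symmetrisable Kac--Moody type, over any field, are properly stratified with respect to any convex order. This yields integral PBW bases in every type. In symmetric type these bases are categorified by standard modules, and the canonical basis expands positively in them.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\g$ be a symmetrisable Kac--Moody algebra and let $\f$ be the integral form of the positive half of its quantised enveloping algebra. The KLR algebras $R(\nu)$ of Khovanov, Lauda and Rouquier \cite{KL1,KL2,Rou1} are graded algebras whose projective modules categorify $\f$. Our subject is the standard modules of $R(\nu)$ and their relation to PBW bases. We place no restriction on $\g$, on the ground field $k$, or on the polynomials $Q_{ij}$ which define $R(\nu)$.

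We first recall what is known. A convex order on the positive roots singles out the semicuspidal modules. These exist in weights $\nu$ proportional to a root, and are the modules over a quotient $S(\nu)$ of $R(\nu)$. Take a sequence $\pi=(L_1,\ldots,L_l)$ of simple semicuspidal modules whose weights decrease in the convex order, and let $\D(L_a)$ be the projective cover of $L_a$ among semicuspidal modules. The proper standard and standard modules are
\[
\oD(\pi)=L_1\circ\cdots\circ L_l,\qquad \D(\pi)=\D(L_1)\circ\cdots\circ\D(L_l).
\]
In every type the heads of the modules $\oD(\pi)$ classify the simple modules \cite{TW}; see also \cite{McN1,Kle1}. The harder statements are that the modules $\D(\pi)$ are Ext-orthogonal to the duals of the $\oD(\pi)$, that they filter the projective modules, and that they categorify a PBW basis.

In finite type these statements are due to Kato \cite{Kat} and to Brundan, Kleshchev and McNamara \cite{BKM}. McNamara \cite{McN2} proved them in symmetric affine type, for the geometric KLR algebras in characteristic zero, and deduced that the canonical basis expands positively in any PBW basis. Kleshchev and Muth \cite{KM} extended the stratification to large characteristic. The strongest results that we know of are Murata's. In \cite{Mur1} he obtains the stratification in all affine types over any field. In \cite{Mur2} he identifies the classes of the standard modules with the PBW basis in untwisted affine type, provided that certain Schur algebras are semisimple. For indefinite $\g$, the stratifications of \cite{Mur1} split off finitely many real roots coming from a reduced word, and leave all the imaginary roots together in one stratum.

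We now describe our results. The first is an explicit resolution of $S(\nu)$ by projective $R(\nu)$-modules, of length less than the height of $\nu$ (Theorem \ref{acyclic}). From it we deduce Ext-orthogonality, standard filtrations of projective modules and BGG reciprocity, for every $\g$, $k$ and $Q_{ij}$ and every convex order, or even convex preorder (Theorems \ref{ext} and \ref{flag}).

Next we construct, for every $\g$ and every convex order, an almost orthonormal $\Z[q,q^{-1}]$-basis of $\f$ which is unitriangularly related to the canonical basis (Theorem \ref{pbw}). We call it the PBW basis. In affine type it specialises to the basis of Beck and Nakajima \cite{BN}. Its elements are ordered products with one factor for each ray of roots, and we identify these factors in Theorems \ref{real}, \ref{isotropic} and \ref{hyperbolic}. On a real ray they are divided powers of a braid group translate of a generator. On an isotropic ray they are Schur functions. On a ray of negative norm they are the words in a set of free generators, and the standard modules have the same description as words over any field.

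When $\g$ is any symmetric Kac--Moody algebra and $R(\nu)$ is geometric in characteristic zero, the standard modules categorify the PBW basis. Consequently the transition matrix from the canonical basis to the PBW basis is unitriangular with off-diagonal entries in $q\N[q]$ (Theorem \ref{positive}). This extends the main results of \cite{McN2} to all symmetric types. In general the classes of the standard modules agree with the PBW basis up to a unitriangular change of basis within each imaginary factor. One might hope that this change of basis is always trivial for a good choice of $k$ and $Q_{ij}$. That is false: Theorem \ref{twisted} shows that no choice works in the twisted affine type $D_{\ell+1}^{(2)}$. We do not compute this change of basis in general. Nor do we give a closed formula for the free generators on a ray of negative norm, which we define by projecting canonical basis elements.

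The proof of Theorem \ref{acyclic} uses no geometry and no case analysis. The resolution is a truncation of the complex of induction and restriction functors familiar from the work of Deligne and Lusztig \cite{DL}. Its Euler characteristic has the shape of Reineke's solution of the Harder--Narasimhan recursion \cite{Rei}. We bound the Krull dimension of its higher homology by a version of the growth estimate of \cite[\S15]{McN2}, and the acyclicity lemma of Peskine and Szpiro then forces that homology to vanish. Different resolutions were found in finite type $A$ in \cite{BKS}.

\section{The Algebra $\f$}

Let $(I,\cdot)$ be a Cartan datum in the sense of \cite{Lus1}. We call it symmetric if $i\cdot i=2$ for all $i\in I$. Let $\n$ be the positive nilpotent part of the corresponding Kac--Moody algebra over $\Q$, let $\Phi^+\subset\N I$ be the set of positive roots, and write $|\nu|$ for the height of $\nu\in\N I$.

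Put $\A=\Z[q,q^{-1}]$, where $q$ is Lusztig's $v^{-1}$. Let $\f=\bigoplus_{\nu\in\N I}\f_\nu$ be the $\A$-form of Lusztig's algebra, generated by the divided powers $\theta_i^{(n)}$. Setting $q=1$ and tensoring with $\Q$ turns $\f$ into $U(\n)$. We give $\f\otimes\f$ the product
\[
(x\otimes y)(x'\otimes y')=q^{-\mu\cdot\la}xx'\otimes yy'\qquad (y\in\f_\mu,\ x'\in\f_\la).
\]
Let $r\colon\f\to\f\otimes\f$ be the homomorphism with $r(\theta_i)=\theta_i\otimes1+1\otimes\theta_i$. Lusztig's symmetric bilinear form satisfies $\langle\theta_i,\theta_j\rangle=\delta_{ij}(1-q^{i\cdot i})^{-1}$ and $\langle xy,z\rangle=\langle x\otimes y,r(z)\rangle$.

A set of vectors is \emph{almost orthonormal} if its Gram matrix has entries in $\Z[[q]]$ and is the identity modulo $q$. The canonical basis $\B$ is an almost orthonormal $\A$-basis of $\f$ consisting of bar-invariant elements. Any bar-invariant $x\in\f$ with $\langle x,x\rangle\in1+q\Z[[q]]$ lies in $\pm\B$ \cite[14.2.3, 14.4.3]{Lus1}. In particular $\langle x,x\rangle\neq0$ for $x\neq0$.

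We will remove signs with the following observation. Call a square matrix over $\A$ \emph{unitriangulable} if it becomes unitriangular after its rows and its columns are reordered. This property is preserved by direct sums and tensor products.

\begin{lemma}\label{signs}
Let $U$ be unitriangulable.
\begin{enumerate}
\item If $U$ is block triangular with square diagonal blocks, then these blocks are unitriangulable.
\item If $\epsilon$ is a diagonal matrix of signs and $U\epsilon$ is unitriangulable, then $\epsilon=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
There is exactly one way to choose nonzero entries of $U$, one from each row and one from each column, and the chosen entries all equal $1$. In case (1) they lie in the diagonal blocks, which are therefore principal submatrices for the triangular ordering. In case (2) the chosen positions are the same for $U$ and $U\epsilon$.
\end{proof}

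\section{KLR Algebras}

Let $k$ be any field. Put $Q_{ii}=0$. For $i\neq j$ choose polynomials $Q_{ij}(u,v)=Q_{ji}(v,u)$ over $k$ which are homogeneous of degree $-2\,i\cdot j$ when $\deg u=i\cdot i$ and $\deg v=j\cdot j$, and in which $u^{-2i\cdot j/i\cdot i}$ has a nonzero coefficient.

For $\nu\in\N I$ of height $n$, let $\Seq(\nu)$ be the set of words $\ii=i_1\cdots i_n$ with sum $\nu$. The algebra $R(\nu)$ is generated by orthogonal idempotents $e_\ii$ for $\ii\in\Seq(\nu)$ with sum $1$, by elements $y_1,\ldots,y_n$ which commute with these and with each other, and by $\tau_1,\ldots,\tau_{n-1}$. The remaining relations are
\begin{gather*}
\tau_ae_\ii=e_{s_a\ii}\tau_a,\qquad \tau_a\tau_b=\tau_b\tau_a\ \ (|a-b|>1),\qquad \tau_a^2e_\ii=Q_{i_ai_{a+1}}(y_a,y_{a+1})e_\ii,\\
(\tau_af-s_a(f)\tau_a)e_\ii=\delta_{i_a,i_{a+1}}\partial_a(f)e_\ii,\\
(\tau_{a+1}\tau_a\tau_{a+1}-\tau_a\tau_{a+1}\tau_a)e_\ii=\delta_{i_a,i_{a+2}}\frac{Q_{i_ai_{a+1}}(y_a,y_{a+1})-Q_{i_ai_{a+1}}(y_{a+2},y_{a+1})}{y_a-y_{a+2}}e_\ii,
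\end{gather*}
where $f\in k[y_1,\ldots,y_n]$ and $\partial_a(f)=(s_a(f)-f)/(y_a-y_{a+1})$. The grading has $\deg y_ae_\ii=i_a\cdot i_a$ and $\deg\tau_ae_\ii=-i_a\cdot i_{a+1}$. Modules are graded and finitely generated, and $q$ denotes the grading shift. The rest of this section recalls standard facts from \cite{KL1,KL2,Rou1}.

Choose a reduced word for each $w\in S_n$, and let $\tau_w$ be the corresponding product. The elements $\tau_wy_1^{m_1}\cdots y_n^{m_n}e_\ii$ form a basis of $R(\nu)$. Those with $\ell(w)\leq d$ span the $d$-th term $F_d$ of an algebra filtration, and if $\ell(uw)=\ell(u)+\ell(w)=d$ then $\tau_u\tau_w\equiv\tau_{uw}$ modulo $F_{d-1}$. The subalgebra $Z=k[y_1,\ldots,y_n]^{S_n}$ is central, and $R(\nu)$ is free of finite rank over it.

Define $\varphi_ae_\ii$ to be $(\tau_ay_a-y_a\tau_a)e_\ii$ if $i_a=i_{a+1}$, and $\tau_ae_\ii$ otherwise. The products $\varphi_w$ along reduced words satisfy $\varphi_we_\ii=e_{w\ii}\varphi_w$ and
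\begin{equation}\label{intertwiner}
\varphi_{w^{-1}}\varphi_we_\ii=\prod_{a<b,\ w(a)>w(b)}\bigl(Q_{i_ai_b}(y_a,y_b)+\delta_{i_a,i_b}\bigr)e_\ii
\end{equation}
by \cite[Lemma 1.3.1]{KKK}.

For $\nu=\nu_1+\cdots+\nu_l$ there is a restriction functor $\Res_{\nu_1,\ldots,\nu_l}$ to modules over $R(\nu_1)\otimes\cdots\otimes R(\nu_l)$, with left adjoint $\Ind$ and right adjoint $\Coind$. All three functors are exact, and $\Res$ and $\Ind$ preserve projectives, so both adjunctions extend to Ext groups. We write $M_1\circ\cdots\circ M_l$ for $\Ind(M_1\otimes\cdots\otimes M_l)$. The antiautomorphism fixing the generators gives a duality $\circledast$ on finite dimensional modules. It commutes with $\Res$ and exchanges $\Ind$ with $\Coind$.

The module $\Res_{\mu_1,\ldots,\mu_m}(M_1\circ\cdots\circ M_l)$ has a \emph{Mackey filtration}. Its layers are indexed by the matrices $(\eta_{ab})$ over $\N I$ whose row sums are the weights of the $M_a$ and whose column sums are the $\mu_b$. A layer is obtained from $\bigotimes_a\Res_{\eta_{a1},\ldots,\eta_{am}}M_a$ by inducing along the columns and shifting the degree by $-\sum_{a<a',\,b>b'}\eta_{ab}\cdot\eta_{a'b'}$.

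Every simple module is finite dimensional and absolutely simple, and has a unique self-dual shift. From now on, a simple module denoted $L$ is self-dual, and $P(L)$ is its projective cover. Each $R(\nu)$-module $M$ has a class $[M]\in\Q((q))\otimes_\A\f_\nu$, characterised by $\langle\theta_{i_1}\cdots\theta_{i_n},[M]\rangle=\dim_qe_\ii M$. Under this map induction becomes the product and restriction becomes $r$. The classes $[P(L)]$ form an $\A$-basis of $\f$, and $\langle[P(L)],[M]\rangle$ is the graded multiplicity $[M:L]_q$. If $M$ has a finite projective resolution and $N$ is finite dimensional, then $[M]\in\f$ and
\begin{equation}\label{euler}
\langle[M],[N]\rangle=\sum_p(-1)^p\,\overline{\dim_q\Ext^p(M,N\dual)}.
\end{equation}

\begin{lemma}\label{string}
The transition matrix between $\{[P(L)]\}$ and $\B$ is unitriangulable in each weight.
\end{lemma}

\begin{proof}
The two dual bases share the following property. Let $x$ be a basis element, let $i\in I$, and let $m$ be maximal with $\langle\theta_i^m\f,x\rangle\neq0$. Then the functional $y\mapsto\langle\theta_i^{(m)}y,x\rangle$ is given by an element of the same basis, and this element and $m$ determine $x$. For the basis $\{[L]\}$ this is in \cite[\S3.2]{KL1} and \cite{KL2}, and for the dual canonical basis it is \cite[14.3.2, 14.4.3]{Lus1}.

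Fix a sequence $i_1,i_2,\ldots$ containing each element of $I$ infinitely often. The leading exponent of a nonzero $x$ is the lexicographically largest $(m_1,m_2,\ldots)$ with $\langle\theta_{i_1}^{(m_1)}\theta_{i_2}^{(m_2)}\cdots,x\rangle\neq0$. By the property above, the elements of either dual basis have distinct leading exponents, and the corresponding pairings equal $1$. So each basis realises every possible leading exponent exactly once. Ordering both by leading exponent makes the transition matrix unitriangular.
\end{proof}

\section{A Complex of Functors}

In this section and the next we fix a linear function $c\colon\Z I\to\R$. Let $c(\nu)=0$, and put $n=|\nu|$ and $R=R(\nu)$. For $\ii\in\Seq(\nu)$ define
\[
D(\ii)=\{a\mid 1\leq a<n,\ c(i_1+\cdots+i_a)>0\}.
\]
The word $\ii$ is \emph{unstable} if $D(\ii)$ is nonempty. Let $S(\nu)$ be the quotient of $R$ by the ideal generated by the idempotents of the unstable words. This is a steadied quotient in the sense of Webster \cite{Web}. We call $S(\nu)$-modules \emph{semistable}. An \emph{unstable projective} is a summand of a finite sum of shifts of modules $Re_\ii$ with $\ii$ unstable.

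\begin{lemma}\label{easy}
Suppose that $c(\la)=c(\mu)=0$.
\begin{enumerate}
\item The product of a semistable $R(\la)$-module and a semistable $R(\mu)$-module is semistable.
\item If $M$ is semistable, then $\Res_{\la,\mu}M$ is an $S(\la)\otimes S(\mu)$-module.
\item The product of a projective $R(\la)$-module and a projective $R(\mu)$-module is an unstable projective if either factor is.
\end{enumerate}
\end{lemma}

\begin{proof}
An initial segment of a shuffle of two words is a shuffle of initial segments of those words, which gives (1). If $\ii\in\Seq(\la)$ or $\jj\in\Seq(\mu)$ is unstable then so is $\ii\jj$, which gives (2) and (3).
\end{proof}

For $A\subset\{1,\ldots,n-1\}$, let $R_A$ be the subalgebra of $R$ generated by all the $e_\ii$, all the $y_a$, and the $\tau_a$ with $a\notin A$. The sum $e_A$ of the $e_\ii$ with $A\subset D(\ii)$ is a central idempotent of $R_A$. Define an exact functor $K_A$ on $R$-modules by
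\[
K_A(M)=R\otimes_{R_A}e_AM.
\]
It is the sum of the functors $\Ind\circ\Res_{\nu_1,\ldots,\nu_{p+1}}$ over the decompositions of $\nu$ whose proper partial sums have the elements of $A$ as their heights, and have $c>0$.

For $a\in A$ the formula $x\otimes m\mapsto x\otimes m$ defines a map $K_A\to K_{A\setminus\{a\}}$. We multiply it by $(-1)^{|\{b\in A\mid b<a\}|}$ and put $K_p=\bigoplus_{|A|=p}K_A$. This gives a complex
\[
K(M)=\bigl(0\to K_{n-1}(M)\to\cdots\to K_1(M)\to K_0(M)=M\to0\bigr).
\]
Clearly $H_0K(M)=S(\nu)\otimes_RM$. If $P$ is projective and $p>0$, then $K_p(P)$ is an unstable projective, because $e_AP$ is projective over $R_A$.

\begin{proposition}\label{langlands}
If $\ii$ is unstable, then $e_\ii K(M)$ is exact for every $M$.
\end{proposition}

\begin{proof}
For $u\in S_n$ let $\Des(u)=\{a\mid u(a)>u(a+1)\}$ and $\ii u=i_{u(1)}\cdots i_{u(n)}$. The elements $\tau_u$ with $\Des(u)\subset A$ form a basis of $R$ as a right $R_A$-module, and $e_\ii\tau_u=\tau_ue_{\ii u}$. Therefore
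\[
e_\ii K_A(M)=\bigoplus_{u\,:\,\Des(u)\subset A\subset D(\ii u)}\tau_u\otimes e_{\ii u}M.
\]
Filter this space by the length of $u$. The $d$-th term of the filtration is the image of $e_\ii F_d\otimes e_AM$, so the differential preserves the filtration. Consider the image of $\tau_u\otimes m$ in $K_{A\setminus\{a\}}(M)$. If $a\notin\Des(u)$, it lies in the summand indexed by the same $u$. If $a\in\Des(u)$, it equals $\tau_{us_a}\otimes\tau_am$ up to terms of length less than $\ell(u)$, so it vanishes in the associated graded complex.

Thus the associated graded complex is a direct sum over $u\in S_n$. The summand for $u$ is $e_{\ii u}M$ tensored with the simplicial complex of chains whose basis is the set of $A$ with $\Des(u)\subset A\subset D(\ii u)$. It is exact unless $\Des(u)=D(\ii u)$.

It remains to show that this equality is impossible. Suppose that it holds, and put $z_a=c(i_{u(1)}+\cdots+i_{u(a)})$, so that $z_0=z_n=0$. Let $\chi$ be the indicator function of $\{1,\ldots,b\}$ for some $b$. Then
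\[
c(i_1+\cdots+i_b)=\sum_{a=1}^n\chi(u(a))(z_a-z_{a-1})=\sum_{a=1}^{n-1}z_a\bigl(\chi(u(a))-\chi(u(a+1))\bigr).
\]
If $a\in\Des(u)$, then $z_a>0$ and the difference in brackets is at most $0$. Otherwise $z_a\leq0$ and the difference is at least $0$. So $c(i_1+\cdots+i_b)\leq0$ for all $b$, contradicting the instability of $\ii$.
\end{proof}

\begin{remark}
The last step is a form of the combinatorial lemma of Langlands, which plays a similar role in the inversion of the Harder--Narasimhan recursion \cite{LR}.
\end{remark}

\begin{corollary}\label{recognise}
\begin{enumerate}
\item If $P$ is an unstable projective, then $K(P)$ is exact.
\item Let $Y$ be a finite projective resolution of a semistable module, in which $Y_p$ is an unstable projective for all $p>0$. Then $H_pK(Y_0)=0$ for $p>0$.
\end{enumerate}
\end{corollary}

\begin{proof}
In (1), $K(P)$ is a bounded complex of unstable projectives. By Proposition \ref{langlands}, $\Hom(P',K(P))$ is exact for every unstable projective $P'$. Hence $K(P)$ is contractible.

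For (2), let $T$ be the total complex of the double complex $K(Y)$. By (1), the inclusion $K(Y_0)\to T$ is a quasi-isomorphism. For nonempty $A$ the complex $e_AY$ is exact, so $K_p(Y)$ is exact for $p>0$. Hence the inclusion $Y=K_0(Y)\to T$ is also a quasi-isomorphism.
\end{proof}

\section{Growth and Acyclicity}

Call an $R(\nu)$-module $M$ \emph{stable} if $\Res_{\la,\mu}M=0$ whenever $\la,\mu\neq0$ and $c(\la)\geq0$. The next lemma and its use of intertwiners follow the idea of \cite[\S15]{McN2}.

\begin{lemma}\label{growth}
The support of a stable module in $\operatorname{Spec}Z$ has dimension at most one.
\end{lemma}

\begin{proof}
Let $M$ be stable and fix $\ii\in\Seq(\nu)$. For a nonempty proper subset $X$ of $\{1,\ldots,n\}$, put
\[
f_X=\prod_{a\in X,\ b\notin X,\ i_a\neq i_b}Q_{i_ai_b}(y_a,y_b).
\]
We claim that $f_X$ annihilates $e_\ii M$. The polynomial $f_X$ is unchanged when $X$ is replaced by its complement, so we may assume that $c(\sum_{a\in X}i_a)\geq0$. Let $w$ move $X$ to the front, preserving the order within $X$ and within its complement. Then $e_{w\ii}M=0$, so the left side of (\ref{intertwiner}) acts as zero. The polynomial on the right side divides $f_X$, which proves the claim.

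Let $x\in\overline{k}^{\,n}$ be a common zero of all the $f_X$. Join $a$ to $b$ if $i_a\neq i_b$ and $Q_{i_ai_b}(x_a,x_b)=0$. Some edge leaves each $X$, so the resulting graph is connected. Each $Q_{ij}$ with $i\neq j$ is monic in either variable, up to a nonzero scalar. Hence there are only finitely many $x$ with a given value of $x_1$. So the support of $e_\ii M$ over $k[y_1,\ldots,y_n]$ has dimension at most one, and the same then holds over $Z$.
\end{proof}

We use the acyclicity lemma of Peskine and Szpiro \cite[Lemme 1.8]{PS} in the following form. Let $0\to X_d\to\cdots\to X_0$ be a complex of finitely generated free modules over a Noetherian local ring of depth at least $d$. If $H_p(X)$ has finite length for all $p>0$, then $H_p(X)=0$ for all $p>0$.

\begin{theorem}\label{acyclic}
For every projective $R(\nu)$-module $P$, the complex $K(P)$ is a projective resolution of $S(\nu)\otimes_{R(\nu)}P$.
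\end{theorem}

\begin{proof}
We argue by induction on $n=|\nu|$, the case $n\leq1$ being trivial. It suffices to show that the $R$-bimodule $H=\bigoplus_{p>0}H_pK(R)$ is zero. Note that $He_\jj=\bigoplus_{p>0}H_pK(Re_\jj)$.

If $\jj$ is unstable, then $He_\jj=0$ by Corollary \ref{recognise}(1). Suppose next that $\jj$ is the concatenation of two nonempty words on whose weights $c$ vanishes. Then $Re_\jj=P'\circ P''$, where $P'$ and $P''$ are the projective modules attached to those words. Let $Y$ be the total complex of $K(P')\circ K(P'')$. By induction and exactness of $\circ$, it is a projective resolution of $H_0K(P')\circ H_0K(P'')$. Lemma \ref{easy} shows that $Y$ satisfies the hypotheses of Corollary \ref{recognise}(2). Since $Y_0=Re_\jj$, we get $He_\jj=0$ again.

We have shown that $H$ is stable as a right module. As $Z$ is central and lies in every $R_A$, its left and right actions on $K(R)$ agree. By Lemma \ref{growth}, the support of $H$ over $Z$ has dimension at most one.

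Suppose that $H\neq0$, and let $\mathfrak p$ be a minimal prime of its support. Since $Z$ is a polynomial ring in $n$ variables, $Z_{\mathfrak p}$ has depth at least $n-1$. The localisation $K(R)_{\mathfrak p}$ is a complex of finitely generated free $Z_{\mathfrak p}$-modules of length at most $n-1$, and its higher homology $H_{\mathfrak p}$ has finite length. The acyclicity lemma gives $H_{\mathfrak p}=0$, a contradiction.
\end{proof}

For a semistable simple module $L$, let $\D(L)=S(\nu)\otimes_RP(L)$. This is the projective cover of $L$ over $S(\nu)$.

\begin{corollary}\label{vanish}
If $N$ is semistable, then $\Ext^p_{R(\nu)}(\D(L),N)=0$ for all $p>0$.
\end{corollary}

\begin{proof}
There are no nonzero maps from an unstable projective to $N$.
\end{proof}

We now pass to $\f$. For $c(\nu)=0$ define
\[
J_\nu=\sum_{\la+\mu=\nu,\ c(\la)>0}\f_\la\f_\mu,\qquad \f_{c,\nu}=\{x\in\f_\nu\mid\langle J_\nu,x\rangle=0\}.
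\]
These definitions do not involve $k$ or the polynomials $Q_{ij}$.

\begin{corollary}\label{split}
The classes $[P(L)]$ with $L$ not semistable form an $\A$-basis of $J_\nu$. The classes $[\D(L)]$ with $L$ semistable form an $\A$-basis of $\f_{c,\nu}$. We have $\f_\nu=J_\nu\oplus\f_{c,\nu}$, and the projection $\pr$ onto $\f_{c,\nu}$ sends $[P(L)]$ to $[\D(L)]$ when $L$ is semistable.
\end{corollary}

\begin{proof}
A product of projectives whose first factor has $c>0$ has no nonzero semistable quotient. So $J_\nu$ lies in the span of the $[P(L)]$ with $L$ not semistable. On the other hand $[K_p(P)]\in J_\nu$ for every projective $P$ and $p>0$, so Theorem \ref{acyclic} gives
\[
[S(\nu)\otimes_RP]\in[P]+J_\nu.
\]
If $L$ is not semistable, this says that $[P(L)]\in J_\nu$, which proves the first claim. If $L$ is semistable, it says that $[\D(L)]\equiv[P(L)]$ modulo $J_\nu$. Hence $\f_\nu$ is the direct sum of $J_\nu$ and the span of the $[\D(L)]$. By the first claim, the class of any semistable module is orthogonal to $J_\nu$. As $J_\nu\cap\f_{c,\nu}=0$, the remaining claims follow.
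\end{proof}

\section{Convex Orders and Proper Standard Modules}

\begin{definition}
A convex preorder is a total preorder $\preceq$ on $\Phi^+$ with the following property. For each equivalence class $C$ and each finite set of roots, there is a linear function $c\colon\Z I\to\R$ which, on that set, is positive at the roots $\succ C$, zero at the roots in $C$, and negative at the roots $\prec C$. It is a convex order if each class consists of proportional roots.
\end{definition}

By \cite[Lemma 1.10]{TW}, this includes all convex preorders in the sense of Tingley and Webster, and hence all the convex orders of \cite{McN2}. Examples are obtained by comparing the values of $h(\alpha)/|\alpha|$ for a linear function $h$.

Fix a convex preorder. When working in weight $\nu$, we write $c_C$ for a function as in the definition, where the finite set contains all positive roots of height at most $|\nu|$. Let $\N C$ be the monoid generated by $C$. Evaluating $c_C$ shows that a nonzero weight lies in $\N C$ for at most one class $C$.

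For $\nu\in\N C$, an $R(\nu)$-module $M$ is \emph{semicuspidal} if $\Res_{\la,\mu}M\neq0$ implies that $\la$ is a sum of roots $\preceq C$ and $\mu$ is a sum of roots $\succeq C$. The results of this section are known \cite[\S2]{TW}. We include short proofs in the form that we need.

\begin{lemma}\label{count}
Let $\nu\in\N C$ and $c=c_C$. An $R(\nu)$-module is semicuspidal if and only if it is semistable. The number of semicuspidal simple $R(\nu)$-modules is $\dim U(\n_C)_\nu$, where $\n_C$ is the sum of the root spaces for roots in $C$.
\end{lemma}

\begin{proof}
Write $U=U(\n)$. Let $\n_{>0}$, $\n_{\leq0}$ and so on be the sums of the root spaces on which $c$ has the indicated sign. The PBW theorem gives $U=\n_{>0}U\oplus U(\n_{\leq0})$.

Semicuspidal modules are clearly semistable. For the converse it suffices to treat a semistable simple module $L$. At $q=1$ the pairing with $[L]$ becomes a functional on $U_\nu$, whose value on the monomial indexed by $\ii$ is $\dim e_\ii L$. It vanishes on $\n_{>0}U$. If $\Res_{\la,\mu}L\neq0$, it does not vanish on $U_\la U_\mu$, so $U(\n_{\leq0})_\la\neq0$. Thus $\la$ is a sum of roots $\preceq C$. The argument for $\mu$ is the mirror image.

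By Corollary \ref{split}, $\f_\nu/J_\nu$ is free, and its rank is the number in question. At $q=1$ it becomes $(U/\n_{>0}U)_\nu\cong U(\n_{\leq0})_\nu=U(\n_C)_\nu$.
\end{proof}

In particular $S(\nu)$, $J_\nu$ and $\f_{c,\nu}$ do not depend on the choice of $c=c_C$. We put $\f_C=\bigoplus_{\nu\in\N C}\f_{c,\nu}$. By Lemma \ref{easy}(1) and Corollary \ref{split}, it is a subalgebra of $\f$.

A \emph{type} of weight $\nu$ is a sequence $t=(\nu_1,\ldots,\nu_l)$ with sum $\nu$, where $0\neq\nu_a\in\N C_a$ and $C_1\succ\cdots\succ C_l$. For types of the same weight we write $t'<t$ if, at the first index $a$ where they differ, either $C'_a\prec C_a$, or $C'_a=C_a$ and $|\nu'_a|<|\nu_a|$. This is a partial order.

\begin{lemma}\label{mackey}
Let $M_1,\ldots,M_l$ be semicuspidal modules whose weights form a type $t$. Then $\Res_{t'}(M_1\circ\cdots\circ M_l)=0$ unless $t'\leq t$, and $\Res_t(M_1\circ\cdots\circ M_l)\cong M_1\otimes\cdots\otimes M_l$.
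\end{lemma}

\begin{proof}
Consider a nonzero Mackey layer $(\eta_{ab})$. We have $\nu'_1=\sum_a\eta_{a1}$, and $\eta_{a1}$ is a sum of roots $\preceq C_a$. Applying $c_{C_1}$ shows that $C'_1\preceq C_1$, and that if equality holds then $\eta_{a1}=0$ for $a>1$. In that case $\nu'_1=\eta_{11}$, so either $|\nu'_1|<|\nu_1|$ or $\nu'_1=\nu_1$. If $\nu'_1=\nu_1$, then $\eta_{11}$ is the only nonzero entry in the first row and column. We delete them and repeat the argument.
\end{proof}

A \emph{root partition} is a sequence $\pi=(L_1,\ldots,L_l)$ of semicuspidal simple modules whose weights form a type $t(\pi)$. Put $L_\pi=L_1\otimes\cdots\otimes L_l$ and $\oD(\pi)=\Ind L_\pi$.

\begin{theorem}\label{classify}
The module $\oD(\pi)$ has a self-dual simple head $L(\pi)$, and $\Res_{t(\pi)}L(\pi)\cong L_\pi$. Every other composition factor is a shift of some $L(\sigma)$ with $t(\sigma)<t(\pi)$. The modules $L(\pi)$ list the simple modules without repetition.
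\end{theorem}

\begin{proof}
By adjunction, the restriction of any nonzero quotient of $\oD(\pi)$ contains $L_\pi$. By Lemma \ref{mackey} this is all of $\Res_{t(\pi)}\oD(\pi)$. So the head is simple with restriction $L_\pi$, and it is self-dual because $L_\pi$ is. The type $t(\pi)$ is the largest one at which the restriction of $L(\pi)$ is nonzero, so $L(\pi)$ determines $\pi$. By Lemma \ref{count} and the PBW theorem, the number of root partitions of $\nu$ is $\dim U(\n)_\nu$, which is the number of simple $R(\nu)$-modules. The claim about composition factors now follows from Lemma \ref{mackey}.
\end{proof}

\section{Standard Modules}

For a root partition $\pi=(L_1,\ldots,L_l)$, define
\[
\D(\pi)=\D(L_1)\circ\cdots\circ\D(L_l),\qquad\nabla(\pi)=\oD(\pi)\dual\cong\Coind L_\pi,
\]
and let $P(\pi)=P(L(\pi))$.

\begin{theorem}\label{ext}
Let $\pi$ and $\sigma$ be root partitions of $\nu$, where $\pi$ has $l$ terms. Then $\D(\pi)$ has projective dimension at most $|\nu|-l$, and
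\[
\Ext^p(\D(\pi),\nabla(\sigma))\cong\begin{cases}k&\text{if $p=0$ and $\pi=\sigma$,}\\0&\text{otherwise.}\end{cases}
\]
\end{theorem}

\begin{proof}
By Theorem \ref{acyclic}, the product of the complexes $K(P(L_a))$ is a projective resolution of $\D(\pi)$ of the stated length. The two adjunctions identify the Ext group with each of
\[
\Ext^p\bigl(\textstyle\bigotimes_a\D(L_a),\Res_{t(\pi)}\nabla(\sigma)\bigr)\qquad\text{and}\qquad\Ext^p\bigl(\Res_{t(\sigma)}\D(\pi),L_\sigma\bigr).
\]
By Lemma \ref{mackey} it vanishes unless $t(\pi)=t(\sigma)$, and in that case it is $\Ext^p(\bigotimes_a\D(L_a),L_\sigma)$. The K\"unneth formula and Corollary \ref{vanish} finish the proof.
\end{proof}

By (\ref{euler}), the classes $[\D(\pi)]$ lie in $\f$ and are dual to the classes $[\oD(\pi)]$. The latter are unitriangularly related to the $[L(\pi)]$. Hence the $[\D(\pi)]$ form an $\A$-basis of $\f$, and
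\begin{equation}\label{bgg}
[P(\pi)]=\sum_\sigma[\oD(\sigma):L(\pi)]_q\,[\D(\sigma)].
\end{equation}
We lift this identity to a filtration by comparing dimensions. Murata \cite{Mur1} also derives his stratifications from an identity of this kind.

\begin{theorem}\label{flag}
The module $P(\pi)$ has a finite filtration by shifts of standard modules, in which $\D(\sigma)$ has graded multiplicity $[\oD(\sigma):L(\pi)]_q$. The top layer is $\D(\pi)$, and all other layers have type greater than $t(\pi)$.
\end{theorem}

\begin{proof}
Write $P=P(\pi)$ and $d_\sigma=[\oD(\sigma):L(\pi)]_q$. List the types as $t_1,\ldots,t_m$, so that larger types come earlier. Let $P_j$ be the submodule generated by the subspaces $\Res_{t_i}P$ with $i\leq j$. Then $P_m=P$ by Theorem \ref{classify}.

Put $N=P/P_{j-1}$. No composition factor of $N$ has type $t_i$ with $i<j$, and those of type $t_i$ with $i>j$ are killed by $\Res_{t_j}$. So every composition factor of $\Res_{t_j}N$ is a shift of some $L_\sigma$ with $t(\sigma)=t_j$. In particular $\Res_{t_j}N$ is a module over a tensor product of semicuspidal algebras. For $\sigma$ of type $t_j$ we have
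\[
\Hom(\Res_{t_j}N,L_\sigma)\cong\Hom(N,\nabla(\sigma))=\Hom(P,\nabla(\sigma)),
\]
since $\Res_{t_i}\nabla(\sigma)=0$ for $i<j$. Thus $L_\sigma$ has graded multiplicity $d_\sigma$ in the head of $\Res_{t_j}N$. Taking a projective cover over the semicuspidal algebras and inducing, we obtain a surjection
\[
\bigoplus_{t(\sigma)=t_j}d_\sigma\,\D(\sigma)\longrightarrow P_j/P_{j-1}.
\]
By (\ref{bgg}), the graded dimensions of the sources add up to that of $P$. So all these surjections are isomorphisms. The last sentence follows from Theorem \ref{classify}.
\end{proof}

\begin{remark}
For a type $t$ let $S(t)=\bigotimes_aS(\nu_a)$. The module $\Ind S(t)$ is a sum of shifts of the standard modules of type $t$. By Lemma \ref{mackey} its endomorphisms are given by the right action of $S(t)$, and it is free of finite rank for this action. Together with Theorem \ref{flag}, this says that $R(\nu)$ is properly stratified in the sense of \cite{Kle2,KM}, with strata $S(t)$.
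\end{remark}

Let $\f^t$ be the span of the $[\D(\pi)]$ of type $t=(\nu_1,\ldots,\nu_l)$, and put $\f^{>t}=\sum_{t'>t}\f^{t'}$.

\begin{proposition}\label{factor}
\begin{enumerate}
\item Multiplication is an isometric isomorphism of $\A$-modules $\bigotimes_a(\f_{C_a})_{\nu_a}\to\f^t$, and $\f_\nu$ is the orthogonal direct sum of the $\f^t$.
\item If $x_a\in\f_{\nu_a}$, then $x_1\cdots x_l\in\pr(x_1)\cdots\pr(x_l)+\f^{>t}$.
\item If $0\neq\nu\in\N C$, then $(\nu)$ is the smallest type of weight $\nu$, and $J_\nu=\f^{>(\nu)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $x_a\in\f_{\nu_a}$ and any module $M$ we have
\[
\langle x_1\cdots x_l,[M]\rangle=\langle x_1\otimes\cdots\otimes x_l,[\Res_tM]\rangle.
\]
Take $M=\D(\sigma)$. Then Lemma \ref{mackey} and the symmetry of the form give the metric statements in (1), and the rest of (1) follows from Corollary \ref{split}. Now take $M=\oD(\sigma)$, so that the pairing is the coefficient of $[\D(\sigma)]$ in $x_1\cdots x_l$. It vanishes unless $t(\sigma)\geq t$, and when $t(\sigma)=t$ it depends only on the $\pr(x_a)$. This gives (2).

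For (3), a type with $l\geq2$ has $C_1\succ C$, since otherwise $c_C(\nu)<0$. So it is greater than $(\nu)$, and $\f^t\subset J_\nu$. Equality follows from $\f_\nu=J_\nu\oplus\f^{(\nu)}$.
\end{proof}

\section{The PBW Basis}

Let $\B_C$ be the set of $b\in\B$ which have a nonzero weight $\nu\in\N C$ and do not lie in $J_\nu$. For $b\in\B_C$ put $E_b=\pr(b)$. Given a sequence $\bb=(b_1,\ldots,b_l)$ with $b_a\in\B_{C_a}$ and $C_1\succ\cdots\succ C_l$, let $t(\bb)$ be the sequence of its weights, and define
\[
E_\bb=E_{b_1}\cdots E_{b_l}.
\]
We call $\{E_\bb\}$ the \emph{PBW basis}. It depends only on the Cartan datum and the convex preorder.

\begin{theorem}\label{pbw}
\begin{enumerate}
\item Each $J_\nu$ is spanned by a subset of $\B$, and $\{1\}\cup\{E_b\mid b\in\B_C\}$ is an $\A$-basis of $\f_C$.
\item The elements $E_\bb$ form an almost orthonormal $\A$-basis of $\f$.
\item There is a bijection $\bb\mapsto G_\bb$ onto $\B$ such that
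\[
G_\bb\in E_\bb+\sum_{t(\bb')>t(\bb)}q\Z[q]\,E_{\bb'}.
\]
\item For any $k$ and $Q_{ij}$, and any $0\neq\nu\in\N C$, the matrix $U_\nu$ expressing the classes $[\D(L)]$ of weight $\nu$ in terms of the $E_b$ is unitriangulable.
\end{enumerate}
\end{theorem}

\begin{proof}
We prove the four statements together by induction on the height of the weight $\nu$. Call a sequence or a type \emph{long} if it has at least two terms, and let $V$ be the sum of the $\f^t$ over the long types of weight $\nu$. By Proposition \ref{factor}(3), $V=J_\nu$ if $\nu$ lies in some $\N C$. Otherwise $V=\f_\nu$. By induction and Proposition \ref{factor}(1), the $E_\bb$ with $\bb$ long form an almost orthonormal basis of $V$.

The submodules $J_{\nu_a}$ are stable under the bar involution, so $\pr(\overline{E_{b_a}})=\pr(\overline{b_a})=E_{b_a}$. Proposition \ref{factor}(2) then gives $\overline{E_\bb}\in E_\bb+\f^{>t(\bb)}$. By Lusztig's lemma \cite[24.2.1]{Lus1}, each long $\bb$ determines a bar-invariant element $G_\bb$ of the form shown in (3). These elements are an almost orthonormal basis of $V$. Hence there are signs $\epsilon_\bb$ with $\epsilon_\bb G_\bb\in\B$. This proves (1).

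Suppose that $\nu\in\N C$ and that $b\in\B_C$ has weight $\nu$. Write $b=E_b+\sum x_\bb E_\bb$, summed over long $\bb$, with $x_\bb\in\A$. For long $\bb'$ we have $E_{\bb'}\equiv G_{\bb'}$ modulo $q\Z[q]\B$ and $G_{\bb'}\neq\pm b$. Therefore
\[
\sum_\bb x_\bb\langle E_\bb,E_{\bb'}\rangle=\langle b,E_{\bb'}\rangle\in q\Z[[q]].
\]
The Gram matrix is invertible over $\Z[[q]]$, so $x_\bb\in q\Z[q]$. Put $G_{(b)}=b$ and $\epsilon_{(b)}=1$. This proves (2), and proves (3) apart from the signs.

Finally, let $U$ be the matrix expressing the $[P(\pi)]$ in terms of the canonical basis elements $\epsilon_\bb G_\bb$. It is unitriangulable by Lemma \ref{string}. Modulo larger types we have $[P(\pi)]\equiv[\D(\pi)]$ and $G_\bb\equiv E_\bb$. So $U$ is block triangular with respect to type, and its diagonal block at $t=(\nu_1,\ldots,\nu_l)$ is
\[
(U_{\nu_1}\otimes\cdots\otimes U_{\nu_l})\operatorname{diag}(\epsilon_\bb).
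\]
These blocks are unitriangulable by Lemma \ref{signs}(1). For $l=1$ this is (4). For $l\geq2$ the tensor product is unitriangulable by induction, so $\epsilon_\bb=1$ by Lemma \ref{signs}(2).
\end{proof}

\section{Real and Isotropic Roots}

In this section and the next, $\prec$ is a convex order. A class is then either a single real root, or a set of proportional imaginary roots. We call an imaginary class \emph{isotropic} if its roots have norm zero, and \emph{hyperbolic} if they have negative norm.

For the moment extend scalars to $\Q(q)$. Fix $i\in I$, and put $\f'=(\theta_i\f)^\perp$ and $\f''=(\f\theta_i)^\perp$. These are subalgebras, and $\f=\sum_m\theta_i^m\f'=\sum_m\f''\theta_i^m$. Lusztig's braid operator $T_i=T'_{i,-1}$ restricts to an isometric algebra isomorphism $\f''\to\f'$, which acts by $s_i$ on weights \cite[38.1.2, 38.1.6, 38.2.1]{Lus1}. It carries the nonzero orthogonal projections of elements of $\B$ to $\f''$ bijectively onto their nonzero orthogonal projections to $\f'$ \cite[Theorem 1.2]{Lus2}.

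For any linear function $c$ with $c(\nu)=0$, let $\mathcal E(c,\nu)$ be the set of nonzero orthogonal projections of elements of $\B$ to $\f_{c,\nu}$.

\begin{lemma}\label{reflect}
If $c(i)>0$, then $\mathcal E(c,\nu)=T_i\,\mathcal E(c\circ s_i,s_i\nu)$.
\end{lemma}

\begin{proof}
Since $c(i)>0$, we have $\f_{c,\nu}\subset\f'$. We claim that $\f_{c,\nu}$ is the orthogonal complement in $\f'_\nu$ of the products $\f'_\la\f'_\mu$ with $c(\la)>0$. The space $J_\nu$ is spanned by products $xy$ in which $c$ is positive on the weight of $x$. Moving powers of $\theta_i$ from $y$ to $x$ preserves this condition, so we may take $y\in\f'$. Modulo $\theta_i\f$ we may also take $x\in\f'$. This proves the claim.

The function $c\circ s_i$ is negative at $i$, and the mirror image of this argument describes $\f_{c\circ s_i,s_i\nu}$ in the same way inside $\f''$. So $T_i$ maps it onto $\f_{c,\nu}$ and intertwines the orthogonal projections onto these subspaces. The projections from $\f$ factor through those to $\f''$ and $\f'$, so the lemma follows from Lusztig's theorem.
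\end{proof}

Let $\alpha$ be a positive real root. Write $\alpha=s_{i_1}\cdots s_{i_m}(j)$, where $s_{i_1}\cdots s_{i_m}s_j$ is reduced. The roots $\beta_a=s_{i_1}\cdots s_{i_{a-1}}(i_a)$ are positive and different from $\alpha$. Put $\varepsilon_a=1$ if $\beta_a\succ\alpha$ and $\varepsilon_a=-1$ if $\beta_a\prec\alpha$, and define
\[
E_\alpha^{(n)}=T_{i_1}^{\varepsilon_1}\cdots T_{i_m}^{\varepsilon_m}\bigl(\theta_j^{(n)}\bigr).
\]
Mixed signs are needed because $\alpha$ may have infinitely many roots on each side of it.

\begin{theorem}\label{real}
Let $C=\{\alpha\}$ and $n\geq1$. There is a unique $b\in\B_C$ of weight $n\alpha$, and a unique semicuspidal simple $R(n\alpha)$-module $L$. For any $k$ and $Q_{ij}$ we have $[\D(L)]=E_b=E_\alpha^{(n)}$.
\end{theorem}

\begin{proof}
Uniqueness follows from Lemma \ref{count}, and $[\D(L)]=E_b$ by Theorem \ref{pbw}(4). Choose $c_0=c_C$ for a finite set which also contains every $\beta_a$, and put $c_a=c_{a-1}\circ s_{i_a}$. Then $c_{a-1}(i_a)=c_0(\beta_a)$ has sign $\varepsilon_a$. Apply Lemma \ref{reflect} to $c_{a-1}$ if $\varepsilon_a=1$, and to $c_a$ if $\varepsilon_a=-1$. After $m$ steps we reach $\mathcal E(c_m,nj)=\{\theta_j^{(n)}\}$.
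\end{proof}

We recall some facts from \cite[\S3, Theorem 3.13]{BN} about an affine Cartan datum with minimal imaginary root $\delta$. The Beck--Nakajima basis consists of products $E_+S_{\underline\la}E_-$. Here $E_+$ and $E_-$ are monomials in the real root vectors on the two sides of $\delta$, and $S_{\underline\la}$ is a product of Schur functions in the imaginary root vectors. Each $S_{\underline\la}$ is orthogonal to the basis elements with $E_+E_-\neq1$, and differs from an element of $\B$ by a linear combination of those basis elements.

\begin{theorem}\label{isotropic}
Let $C$ be an isotropic class. There are an affine subdiagram $I'\subset I$ and a product $T$ of operators $T_i^{\pm1}$ such that the elements $E_b$ with $b\in\B_C$ are the images under $T$ of the elements $S_{\underline\la}\neq1$ for $I'$.
\end{theorem}

\begin{proof}
By \cite[Proposition 5.7]{Kac}, a Weyl group element takes the ray of $C$ to the ray of $\delta$ for some affine subdiagram $I'$. We may choose $c_C$ to be nonzero on any prescribed finite set of real roots, with signs determined by $\prec$. So we can apply Lemma \ref{reflect} along a word for this element, and then along a word in the finite Weyl group of $I'$. This reduces us to computing $\mathcal E(c,n\delta)$, where $c$ is positive on the roots which can occur in $E_+$ and negative on those which can occur in $E_-$. The computation takes place in the subalgebra for $I'$.

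A Beck--Nakajima basis element of weight $n\delta$ with $E_+E_-\neq1$ has $E_+\neq1$, so it lies in $J_{n\delta}$. By the count in Lemma \ref{count}, such elements span $J_{n\delta}$ over $\Q(q)$. Hence the $S_{\underline\la}$ of weight $n\delta$ form a basis of $\f_{c,n\delta}$, and each is the projection of an element of $\B$. By Theorem \ref{pbw}(1) they exhaust $\mathcal E(c,n\delta)$.
\end{proof}

In particular, for affine $\g$ and the convex order used in \cite{BN}, our PBW basis is the Beck--Nakajima basis.

\section{Hyperbolic Roots}

Let $C$ be a hyperbolic class, so that $\la\cdot\mu<0$ for all nonzero $\la,\mu\in\N C$. Let $\m\subset\f_C$ be the ideal spanned by the elements of nonzero weight.

\begin{lemma}\label{closed}
If $b,b'\in\B_C$, then $E_bE_{b'}=\pm E_{b''}$ for some $b''\in\B_C$. In particular $\f_C/\m^2$ is free over $\A$.
\end{lemma}

\begin{proof}
Let $\mathcal O\subset\Q(q)$ be the local ring at $q=0$, and let $\mathcal L$ be the $\mathcal O$-span of $1$ and the $E_b$. By almost orthonormality, $\mathcal L$ is a self-dual lattice in $\Q(q)\f_C$, and $x\in\mathcal L$ if and only if $\langle x,x\rangle\in\mathcal O$.

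Let $r_C$ be the sum of the components of $r$ with both weights in $\N C$. The space $\Q(q)\f_C$ is spanned by classes of semicuspidal modules. So $r_C$ maps it to its tensor square by Lemma \ref{easy}(2), and every other nonzero component of $r$ on it has $c_C<0$ on the first factor. Hence, for homogeneous $x,y\in\mathcal L$,
\begin{equation}\label{norm}
\langle xy,xy\rangle=\langle x\otimes y,r_C(x)r_C(y)\rangle.
\end{equation}

We prove by induction on the total height that
\[
\langle xy,xy\rangle\in\langle x,x\rangle\langle y,y\rangle+q\mathcal O,
\]
and hence that $xy\in\mathcal L$. We may assume that $x$ and $y$ have nonzero weights. By induction and duality, $r_C(x)$ and $r_C(y)$ lie in $\mathcal L\otimes\mathcal L$. The term $(x\otimes1)(1\otimes y)$ contributes $\langle x,x\rangle\langle y,y\rangle$ to (\ref{norm}). Any other term which contributes has the form
\[
(x_1\otimes x_2)(y_1\otimes y_2)=q^{-\eta\cdot\eta}x_1y_1\otimes x_2y_2,
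\]
where $x_2$ and $y_1$ have the same nonzero weight $\eta$. The two products lie in $\mathcal L$ by induction, and $-\eta\cdot\eta>0$. This completes the inductive step.

Now $E_bE_{b'}$ is congruent to $bb'$ modulo $J_\nu$, where $\nu$ is its weight. So its coefficients in the basis $\{E_{b''}\}$ are structure constants of $\B$, which are bar-invariant elements of $\A$. They also lie in $\mathcal O$, so they are integers. The sum of their squares is the constant term of $\langle E_bE_{b'},E_bE_{b'}\rangle$, which is $1$.
\end{proof}

Call a semicuspidal simple module of nonzero weight \emph{cuspidal} if it is killed by $\Res_{\la,\mu}$ for all nonzero $\la,\mu\in\N C$.

\begin{theorem}\label{hyperbolic}
Let $C$ be a hyperbolic class.
\begin{enumerate}
\item For any $k$ and $Q_{ij}$, the modules $\D(v_1)\circ\cdots\circ\D(v_m)$, where $(v_1,\ldots,v_m)$ runs over all finite sequences of cuspidal simple modules, list the modules $\D(L)$ for the class $C$ without repetition.
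\item The set $\{1\}\cup\{E_b\mid b\in\B_C\}$ is a free monoid under multiplication.
\end{enumerate}
\end{theorem}

\begin{proof}
For a sequence $v=(v_1,\ldots,v_m)$ of cuspidal simple modules, put
\[
M_v=v_1\circ\cdots\circ v_m,\qquad D_v=[\D(v_1)]\cdots[\D(v_m)].
\]
If $N$ is semicuspidal, then $\langle D_v,[N]\rangle$ is the graded multiplicity of $v_1\otimes\cdots\otimes v_m$ in the restriction of $N$.

Consider a nonzero Mackey layer in a restriction of $M_v$ to weights in $\N C$. The function $c_C$ is at most zero on the partial sums of each row, and these add up to zero over the rows. So the partial sums lie in $\N C$, and by cuspidality each row has only one nonzero entry. Every layer which permutes the factors nontrivially has a positive shift. It follows that $\langle D_w,[M_v]\rangle$ is zero if $w$ is longer than $v$, and lies in $\delta_{vw}+q\N[q]$ if they have the same length.

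By adjunction, $\langle D_v,[N]\rangle$ has a nonzero constant term for every nonzero quotient $N$ of $M_v$. So $M_v$ has a simple head $q^{d(v)}L_v$, where $L_v$ is self-dual, and
\begin{equation}\label{words}
\langle D_w,[L_v]\rangle\in\begin{cases}\{0\}&\text{if $w$ is longer than $v$,}\\ q^{-d(v)}(\delta_{vw}+q\N[q])&\text{if they have the same length.}\end{cases}
\end{equation}
These multiplicities are bar-invariant, so $d(v)\geq0$. Every semicuspidal simple module is some $L_v$. To see this, choose a nonzero restriction to as many nonzero weights in $\N C$ as possible, and apply adjunction to a simple submodule.

We show by induction on the weight $\nu$ of $v$ that the $L_v$ are distinct and that $D_v=[\D(L_v)]$. Let $X$ be the matrix $\langle D_w,[L_v]\rangle$, indexed by the sequences of weight $\nu$ and length at least two. By (\ref{words}),
\[
\det X\in q^{-\sum d(v)}(1+q\Z[q]).
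\]
So these $L_v$ are distinct, and they are exactly the semicuspidal simple modules of weight $\nu$ which are not cuspidal. The matrix $X$ expresses the $D_w$ in terms of the $[\D(L_v)]$. By induction these $D_w$ span $(\m^2)_\nu$. The cokernel of $X$ is therefore a torsion submodule of $\f_C/\m^2$, and is zero by Lemma \ref{closed}. Thus $\det X$ is a bar-invariant unit, and $d(v)=0$ for all $v$. Bar-invariance in (\ref{words}) now gives $\langle D_v,[L_v]\rangle=1$.

Let $\la,\mu\in\N C$ be nonzero with sum $\nu$, and suppose that $N=\Res_{\la,\mu}L_v$ is nonzero. A simple submodule of $N$ is a shift of some $L_u\otimes L_{u'}$. Then $L_v$ is a quotient of a shift of $M_{uu'}$, so $v$ is the concatenation $uu'$. This determines $u$ and $u'$. By induction, the graded multiplicity of $L_u\otimes L_{u'}$ in $N$ is $\langle D_uD_{u'},[L_v]\rangle=1$. So $N$ is a self-dual module whose socle is simple and occurs in $N$ only once. Therefore $N=L_u\otimes L_{u'}$. It follows that $\langle D_w,[L_v]\rangle=\delta_{vw}$ for all $v$ and $w$, which completes the induction. By adjunction and Lemma \ref{easy}, $\D(v_1)\circ\cdots\circ\D(v_m)$ is a projective $S(\nu)$-module. It is thus determined by its class, and (1) follows.

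For (2), call $E_b$ a letter if it does not lie in $\m^2$. By Lemma \ref{closed}, each $E_b$ is a word in the letters up to sign, and the letters give a basis of $\m/\m^2$. By (1), there are as many letters of each weight as there are cuspidal simple modules. So there are as many words as basis elements, and each word equals $\epsilon E_b$ for a sign $\epsilon$ and a different $b$.

The ideal $\m^m$ is spanned by the words of length at least $m$, in the letters or equally in the classes $[\D(v_a)]$. Hence $U_\nu$ is block triangular with respect to length. Its diagonal block for length $m$ is a direct sum of $m$-fold tensor products of blocks for length one, multiplied by the diagonal matrix of the signs $\epsilon$. By Theorem \ref{pbw}(4) and Lemma \ref{signs}, all these signs are $1$.
\end{proof}

\begin{remark}
By Lemma \ref{count}, the numbers $g_\nu$ of cuspidal simple modules satisfy
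\[
1-\sum_\nu g_\nu x^\nu=\prod_{\alpha\in C}(1-x^\alpha)^{\operatorname{mult}\alpha}.
\]
Theorem \ref{hyperbolic} is a categorical form of the fact that $\n_C$ is a free Lie algebra \cite[Corollary 11.12]{Kac}. The division into real, isotropic and hyperbolic cases parallels Bozec's description of the canonical basis at a vertex with zero, one or several loops \cite{Boz}.
\end{remark}

\section{Categorification and Positivity}

Suppose that the Cartan datum is symmetric, and orient the graph having $-i\cdot j$ edges between $i$ and $j$. The \emph{geometric} KLR algebra has $Q_{ij}(u,v)=\prod_{i\to j}(u-v)\prod_{j\to i}(v-u)$ for $i\neq j$. If $k$ has characteristic zero, its classes $[P(L)]$ form the canonical basis \cite{VV,Rou2}.

\begin{theorem}\label{positive}
Let the Cartan datum be symmetric, and fix any convex preorder. For the geometric KLR algebra in characteristic zero, the classes of the standard modules are the elements of the PBW basis, and the classes of the proper standard modules form the dual basis. Moreover
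\[
G_\bb\in E_\bb+\sum_{t(\bb')>t(\bb)}q\N[q]\,E_{\bb'}.
\]
\end{theorem}

\begin{proof}
By Corollary \ref{split}, the map $L\mapsto b=[P(L)]$ is a bijection from the semicuspidal simple modules of nonzero weight for $C$ to $\B_C$, and $[\D(L)]=E_b$. So root partitions $\pi$ correspond to sequences $\bb$, with $[\D(\pi)]=E_\bb$. The element $[P(\pi)]$ of $\B$ is congruent to $E_\bb$ modulo larger types, so it is $G_\bb$. Its off-diagonal coefficients lie in $q\Z[q]$ by Theorem \ref{pbw}(3), and they are graded multiplicities by (\ref{bgg}).
\end{proof}

For other KLR algebras, the standard modules categorify the PBW basis exactly when all the matrices $U_\nu$ are permutation matrices. In untwisted affine type these matrices are controlled by Schur algebras, and they are trivial for the usual parameters in characteristic zero \cite{Mur2}. Our last result shows that twisted types can behave differently.

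\begin{theorem}\label{twisted}
In type $D^{(2)}_{\ell+1}$ with $\ell\geq2$, there is a convex order for which the standard modules do not categorify the PBW basis, whatever the field $k$ and the polynomials $Q_{ij}$.
\end{theorem}

\begin{proof}
Here $I=\{0,1,\ldots,\ell\}$. The two end nodes have norm $2$, the others have norm $4$, and adjacent nodes pair to $-2$. The root $\delta$ is the sum of all the simple roots. Choose a convex order in which $i\succ\delta$ for all $i\neq0$. Let $\mathbf d$ be the word $01\cdots\ell$, and let $L$ be the one-dimensional module on which $e_{\mathbf d}$ acts as $1$ and all $y_a$ and $\tau_a$ act as zero. It is semicuspidal. Put $M=L\circ L$, with generator $z$.

By the Mackey filtration, $\Res_{\delta,\delta}M$ has basis $z$, $\tau_wz$, where $w$ exchanges the two copies of $\mathbf d$. Both vectors have degree zero and belong to the word $\mathbf{dd}$, so each spans a copy of $L\otimes L$. Hence $z\mapsto\tau_wz$ defines a nonzero endomorphism $\phi$ of $M$ of degree zero. We claim that $\phi^2=0$.

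Let $u$ be the shortest permutation taking $\jj=0011\cdots\ell\ell$ to $\mathbf{dd}$, and put $\partial=\tau_1\tau_3\cdots\tau_{2\ell+1}$. For suitable reduced words we have $\tau_w=\tau_u\partial\tau_{u^{-1}}$. The permutation $u$ crosses only strands with different labels, so (\ref{intertwiner}) gives
\[
\tau_{u^{-1}}\tau_ue_\jj=fe_\jj,\qquad f=\prod_{i<j}Q_{ij}(y_{2i+2},y_{2j+1}).
\]
Now $\partial f\partial e_\jj=f'\partial e_\jj$, where $f'=\partial_1\partial_3\cdots\partial_{2\ell+1}(f)$. The element $f$ has degree $4\ell$ and $\partial e_\jj$ has degree $-4\ell$, so $f'$ is a scalar. The only factor of $f$ which involves $y_1$ or $y_2$ is $Q_{01}(y_2,y_3)$, a linear combination of $y_2^2$ and $y_3$. So $\partial_1(f)$ is divisible by $y_1+y_2$, and therefore so is $f'$. Thus $f'=0$, and $\tau_w^2z=0$ as claimed.

Let $L'$ be a simple quotient of the image of $\phi$. It is a quotient of $M$, so $e_{\mathbf{dd}}L'$ is nonzero and concentrated in degree zero, and $L'$ is self-dual. Since the image of $\phi$ lies in its kernel, the constant term of $[M:L']_q$ is at least $2$.

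Suppose that the standard modules categorify the PBW basis. The classes of the semicuspidal simple modules are then dual to an almost orthonormal basis of $\f_C$, so they are almost orthonormal. The Mackey filtration gives
\[
\langle[M],[M]\rangle=2\langle[L],[L]\rangle^2\in2+q\Z[[q]].
\]
Hence all graded composition multiplicities of $M$ lie in $\N[q]$, and the squares of their constant terms add up to $2$. This contradicts the previous paragraph.
\end{proof}

\end{document}
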